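# The $p$-rank strata of the moduli space of curves are irreducible

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every characteristic $p>0$ the locus of curves of genus $g\ge3$ and $p$-rank $f$ is irreducible, for all $0\le f\le g$. For odd $p$ the same holds for hyperelliptic curves of positive $p$-rank. We determine the $a$-number and the Newton polygon of the general curve of each $p$-rank. We also show that every symmetric Newton polygon and every Ekedahl–Oort type of $p$-rank at least $g-\sqrt g$ occurs for a smooth curve of genus $g$.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. Let $\mathcal M_g^f$ be the locus of smooth curves of genus $g$ and $p$-rank $f$ over $k$, and let $\mathcal H_g^f$ be the corresponding locus of hyperelliptic curves. **All statements about hyperelliptic curves assume that $p$ is odd.**

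Write $\mathrm{ord}$ for the Newton polygon, or the Ekedahl–Oort type, of an ordinary elliptic curve. For $n\ge2$, let $\nu_n$ be the polygon with slopes $1/n$ and $(n-1)/n$, each taken $n$ times. Let $\nu_1$ be the polygon of a supersingular elliptic curve.

### Previous results

Chai and Oort proved that the non-supersingular Newton strata of $\mathcal A_g$ are irreducible [CO]. Achter proved the analogue for $\mathrm{GU}(1,n-1)$ [A], and van Hoften and Xiao treated a large class of Shimura varieties of Hodge type [HX]. These proofs use Hecke correspondences, which are not available on $\mathcal M_g$. Much less has been known for curves.

* **Components.** The strata $\mathcal M_g^f$ and $\mathcal H_g^f$ have pure codimension $g-f$, by Faber–van der Geer [FG] and Glass–Pries [GP]. Achter and Pries studied the degenerations and monodromy of their components [AP1, AP2], and asked how many components there are [AP1, §3.2]. For $\mathcal M_g^f$ the answer was known for all $p$ only when $f=g$ or $g\le3$. Even the case $f=g-1$ is listed as open in [P3]. On the basis of computations, [BDGPY] conjectures that $\mathcal H_g^{g-1}$ and $\mathcal H_g^{g-2}$ are irreducible and suggests the same for all $f\ge1$.
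* **Generic invariants.** The generic $a$-number on $\mathcal M_g^f$ was known to be $1$ for $g-3\le f<g$ [P1]. The generic Newton polygon was known for $f\ge g-3$, and on at least one component for $f=g-4$ [AP3, P2]. A smooth curve with polygon $\nu_g$ was known to exist for all $p$ only when $g\le4$.
* **Existence.** Pries proved that every symmetric Newton polygon of $p$-rank $f\ge g-4$ occurs for a smooth curve in every characteristic [P2]. Various special families of polygons occur under congruence conditions on $p$; see for example [LMPT].

### New results

**Theorem A.** *Let $g\ge2$.*

1. *$\mathcal M_g^f$ is irreducible for $0\le f\le g$, provided $(g,f)\ne(2,0)$.*
2. *$\mathcal H_g^f$ is irreducible for $1\le f\le g$. It remains irreducible when the Weierstrass points are ordered.*

The exception is necessary: the number of components of $\mathcal M_2^0$ is a class number, which grows with $p$.

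**Theorem B.** *Let $g\ge2$ and $0\le f<g$. On every irreducible component of $\mathcal M_g^f$ or $\mathcal H_g^f$, the general curve has $a$-number $1$ and Newton polygon $\mathrm{ord}^f\oplus\nu_{g-f}$.*

**Theorem C.** *Let $n\ge2$ and $g\ge n^2-n+1$. Let $\xi$ be a symmetric Newton polygon, or an Ekedahl–Oort type, of dimension $n$. Then there is a smooth curve of genus $g$ over $k$ of type $\xi\oplus\mathrm{ord}^{g-n}$. The locus of such curves has a component whose codimension in $\mathcal M_g$ equals the codimension of the stratum of $\xi$ in $\mathcal A_n$.*

In particular, all types with $g-f\le\sqrt g$ occur. This is the order of magnitude that a dimension count allows, since $\nu_1^n\oplus\mathrm{ord}^{g-n}$ has codimension greater than $n^2/4$ in $\mathcal A_g$. We do not determine the number of components of $\mathcal H_g^0$.

### Method

As in [FG] and [AP1], we degenerate to curves with an elliptic tail. The difficulty is that several components might pass through the same boundary point. We find special boundary points at which the stratum is analytically irreducible. For $p$-rank zero, they are obtained by attaching a supersingular elliptic curve at a zero of an exact regular differential. At such a point we can compute a weighted tangent cone of the stratum.

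Our use of cyclic vectors follows Oort's Cayley–Hamilton method [O1]. Lemma 2.3 is the familiar mechanism behind Igusa's theorem that the Hasse invariant has simple zeros.

## 2. Preliminaries

### 2.1. The boundary

We treat the two moduli problems together. Let $\mathcal X_g$ be either $\overline{\mathcal M}_g$ (with $\mathcal X_1=\overline{\mathcal M}_{1,1}$) or, in the *hyperelliptic case*, $\overline{\mathcal M}_{0,2g+2}$. A point of the latter stands for the stable model of the admissible double cover branched at the marked points.

Let $V_f=V_f(g)\subset\mathcal X_g$ be the closed locus of $p$-rank at most $f$. It is nonempty and has pure codimension $g-f$ ([FG, Thm. 2.3], [GP, Thm. 1]).

The $p$-rank of a stable curve is the $p$-rank of its normalization plus the first Betti number of its dual graph. Hence, if $\kappa$ is the clutching map onto a boundary divisor, $\kappa^{-1}(V_f)$ is empty or of pure codimension $g-f$. It follows that the general member of each component of $V_f$ is smooth of $p$-rank $f$. Since $\kappa$ is étale locally the embedding of a divisor, counting dimensions also gives:

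$$\text{If $S$ is a component of $V_f$, then $\kappa^{-1}(S)$ is a union of components of $\kappa^{-1}(V_f)$.}\tag{1}$$

In the hyperelliptic case the boundary divisors are
$$D_K=\overline{\mathcal M}_{0,K\cup\{*\}}\times\overline{\mathcal M}_{0,K^c\cup\{*\}},$$
where $K$ is a set of labels. If $|K|$ is odd, then $*$ is a branch point on both sides. If $|K|$ is even, it is not, and the $p$-rank does not depend on its position.

A *tail divisor* is $\Delta_1\subset\overline{\mathcal M}_g$, or a divisor $D_I$ with $|I|=3$. Its clutching map has source $\mathcal X_1\times\mathcal X'_{g-1}$. Here $\mathcal X'_{g-1}$ is $\overline{\mathcal M}_{g-1,1}$, or respectively $\mathcal X_{g-1}$ with one label distinguished. The components of the locus $V'_f(g-1)\subset\mathcal X'_{g-1}$ of $p$-rank at most $f$ correspond bijectively to those of $V_f(g-1)$.

**Lemma 2.1.** *For $g\ge2$, every component $S$ of $V_f(g)$ meets a tail divisor.*

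*Proof.* For $\overline{\mathcal M}_g$ this is contained in [AP1, Prop. 3.4]. In the hyperelliptic case (compare [AP2]) we show by induction on $g$ that, given a label $i_0$, the component $S$ meets $D_I$ for some triple $I\not\ni i_0$.

The variety $S$ is complete of positive dimension and $\mathcal M_{0,2g+2}$ is affine. So $S$ meets some $D_K$. By (1), it contains a product $Z_1\times Z_2$ of components of $p$-rank loci in the two factors.

If $|K|$ is odd, we may assume $i_0\notin K$. If $|K|=3$ we are done. Otherwise apply induction to $Z_1$, excluding the label $*$.

If $|K|$ is even, we may assume $|K|\ge4$. Then $Z_1$ is the full preimage of a component $Z$ of a $p$-rank locus in $\overline{\mathcal M}_{0,K}$. Choose $j\in K$, with $j=i_0$ if $i_0\in K$. If $|K|\ge6$, induction gives a point of $Z$ at which a triple $I\subset K\setminus\{j\}$ splits off. If $|K|=4$, take any point of $Z$ and put $I=K\setminus\{j\}$. Letting $*$ collide with $j$ gives a point of $S\cap D_I$. ∎

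### 2.2. Frobenius

Let $X_0$ be a stable curve, let $(R,\mathfrak m)$ be its universal deformation ring over $k$, and let $X/R$ be the universal curve. In the hyperelliptic case, $R$ parametrizes deformations of $X_0$ together with its involution $\iota$. We use this case only when $X_0$ is smooth or consists of two smooth curves meeting at one point.

The ring $R$ is a power series ring. Each node has a formal equation $uv=q$, and its parameter $q$ is one of the coordinates. The map $\operatorname{Spec}R\to\mathcal X_g$ is flat, so the preimage of $V_f$ has pure codimension $g-f$. If this preimage is irreducible, then exactly one component of $V_f$ passes through $X_0$.

The free modules
$$\Omega=H^0(X,\omega_{X/R}),\qquad H=H^1(X,\mathcal O_X)$$
are dual. Let $\varphi$ be the $p$-linear Frobenius of $H$. On a geometric fibre, the $p$-rank is the stable rank of $\varphi$ and the $a$-number is its corank. The transpose of $\varphi$ is the Cartier operator $\mathcal C$.

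If $h\in H$ is fixed by $\varphi$ modulo $\mathfrak m$, then $\varphi^N h$ converges to the unique fixed vector congruent to $h$. So the fixed vectors span a direct summand $H^{\rm et}$, whose rank is the $p$-rank $f_0$ of $X_0$. Its formation commutes with local base change of complete local rings. Put $H'=H/H^{\rm et}$, and let $\Omega'\subset\Omega$ be its dual.

On $H'$ the map $\varphi$ is nilpotent modulo $\mathfrak m$. At each geometric point of $\operatorname{Spec}R$, the $p$-rank is $f_0$ plus the stable rank of $\varphi$ on $H'$, and the $a$-number is the corank of $\varphi$ on $H'$.

We use one fact of semilinear algebra over an algebraically closed field. Suppose that $v,\varphi v,\dots,\varphi^{m-1}v$ is a basis and $\varphi^mv=\sum_{j=1}^m\alpha_j\varphi^{j-1}v$. Then $\varphi$ has corank at most $1$, and
$$\text{the stable rank is at most } r\iff\alpha_1=\dots=\alpha_{m-r}=0.\tag{2}$$
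Indeed, if $\alpha_j$ is the first nonzero coefficient, then $\varphi$ is bijective on the span of $\varphi^{j-1}v,\dots,\varphi^{m-1}v$ and nilpotent on the quotient.

### 2.3. Kodaira–Spencer

For $\eta,\omega\in\Omega$, write $[\eta,\omega]=\langle\nabla\eta,\omega\rangle$ for the Kodaira–Spencer pairing of the Jacobian. It is a one-form on the base with logarithmic poles along the boundary. It is regular if $X_0$ has compact type. We use the following standard facts; see [DM, §1], [OS] and [FC, III.9].

* The Kodaira–Spencer isomorphism identifies logarithmic one-forms on the deformation space of $X_0$ with $H^0(X,\omega_{X/R}^{\otimes2})$. Regular one-forms correspond to quadratic differentials vanishing at the nodes. Thus the residue along $q=0$ is, up to a unit, the value at the corresponding node.
* Under this isomorphism, $[\eta,\omega]$ is the product $\eta\omega$, up to a fixed sign.

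In the hyperelliptic case we restrict these forms to the equivariant deformation space. If $X_0$ is smooth, the cotangent space is then the $\iota$-invariant part of $H^0(X_0,\omega_{X_0}^{\otimes2})$. This part contains all products $\eta\omega$.

**Lemma 2.2.** *Fix a node $uv=q$. Let $A$ be obtained from $R$ by setting some coordinates other than $q$ equal to zero. Suppose that, modulo $q$, the curve $X_A$ is the union of subcurves $Y,Y'$ without a common component, and that the node joins $P\in Y$ to $P'\in Y'$. Let $\eta,\omega\in\Omega\otimes A$ satisfy $\eta|_{Y'}=0$ and $\omega|_Y=0$. Then the coefficient of $dq$ in $[\eta,\omega]$ lies in $A$, and modulo $q$ it is a unit times $\eta(P)\omega(P')$.*

Here values of differentials are taken with respect to local coordinates.

*Proof.* The product $\eta\omega$ vanishes modulo $q$, so $\eta\omega=qQ$ for a quadratic differential $Q$. Modulo $q$, the required coefficient is the residue of the logarithmic form attached to $Q$.

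Let $u$ be the coordinate on $Y$. By hypothesis, near the node we have $\eta=ug_1\,du/u$ and $\omega=vg_2\,dv/v$. The functions $g_1,g_2$ take the values $\eta(P),\omega(P')$ at the node. Hence $Q=-g_1g_2(du/u)^2$, and the claim follows. ∎

Now suppose that $X_0$ has compact type. The de Rham cohomology $H_{\rm dR}$ of the Jacobian contains $\Omega$ as a Lagrangian, with quotient $H$. Its Frobenius kills $\Omega$, so it defines a $p$-linear map $F:H\to H_{\rm dR}$ lifting $\varphi$. Every section $F(h)$ is horizontal.

On a geometric fibre this map is injective, and its image is the kernel of the Verschiebung $V$. Moreover $V|_\Omega=\mathcal C$ [Od]. In particular, on a geometric fibre:

$$\text{If $h\ne0$ and $\varphi h=0$, then $F(h)$ is a nonzero regular form killed by $\mathcal C$.}\tag{3}$$

**Lemma 2.3.** *Work over a base $k[[t_1,\dots,t_m]]$, and let $J=(t_1,\dots,t_l)$. Let $s\in H_{\rm dR}$ be horizontal, with $s\equiv\eta\pmod J$ for some $\eta\in\Omega$. Then for $\omega\in\Omega$ and $i\le l$,*
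$$\partial_i\langle s,\omega\rangle\equiv-[\eta,\omega](\partial_i)\pmod J.$$

*Proof.* Write $s=\eta+\sum_{j\le l}t_js_j$. Since $\langle\eta,\omega\rangle=0$, the left side is congruent to $\langle s_i,\omega\rangle$. Horizontality gives $\nabla_i\eta+s_i\equiv0\pmod J$. ∎

## 3. Curves of $a$-number one

Let $C$ be a smooth curve of genus $g\ge1$, $p$-rank $f$ and $a$-number $1$. Put $n=g-f$. Over its deformation ring, $H'$ has a basis $e_j=\varphi^{j-1}e_1$, for $1\le j\le n$, and
$$\varphi e_n=\sum_{j=1}^n a_je_j,\qquad a_j\in\mathfrak m.$$
Let $\omega_1,\dots,\omega_n$ be the dual basis of $\Omega'$. On $C$, the form $\omega_1$ spans $\ker\mathcal C$, and $\mathcal C\omega_j=\omega_{j-1}$ for $j\ge2$.

**Proposition 3.1.** *The elements $a_1,\dots,a_n$ are part of a system of coordinates of $R$. The reduced locus $V_f$ is smooth at $C$ and is given there by $A=R/(a_1,\dots,a_n)$. Its conormal space is spanned by $\omega_1\omega_1,\dots,\omega_1\omega_n$.*

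*Proof.* Lift $e_n$ to $h\in H$ with $\varphi h\equiv0\pmod{\mathfrak m}$. Then $a_j=\langle F(h),\omega_j\rangle$. By (3) and Lemma 2.3, at the closed point $da_j$ is a nonzero multiple of $\omega_1\omega_j$. These products are linearly independent, because multiplication by $\omega_1$ is injective. Now apply (2). ∎

**Proposition 3.2.** *Let $g\ge2$, and let $S$ be a component of $V_f(g)$ whose general member has $a$-number $1$. For general $C\in S$:*

1. *All zeros of $\omega_1$ are simple if $p$ is odd, and double if $p=2$. In the hyperelliptic case, $\omega_1$ does not vanish at any Weierstrass point.*
2. *If $n\ge2$, there is a zero $P$ of $\omega_1$ with $\omega_2(P)\ne0$.*

*Proof.* Over $A$, the image of $\varphi$ spans a direct summand of $H$ of corank one, with annihilator $A\omega_1$. So $\omega_1$ generates the kernel of the relative Cartier operator, also after any base change.

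Choose $C$ so that $\omega_1$ has as many distinct zeros on $C$ as on the geometric generic member of $S$. Let $Q$ be a zero, of order $\rho=p^i\rho'$ with $p\nmid\rho'$. In a local coordinate $s$ at $Q$, write $\omega_1=u(s)s^\rho ds$ with $u$ a unit.

The zero does not split over $A$. So, in a relative coordinate $\tilde s$ lifting $s$, its Weierstrass polynomial has the form $(\tilde s^{\,p^i}-t)^{\rho'}$. Here $t\in\mathfrak m_A$, since $-\rho't$ is one of the coefficients. Along a tangent vector to $S$, with $\tilde s=s+\epsilon\gamma(s)$ and $t=\epsilon t_1$, this polynomial becomes
$$s^\rho+\epsilon\big(\rho\gamma(s)s^{\rho-1}-\rho't_1s^{\rho-p^i}\big).$$
Modulo $s^\rho$, the coefficient of $\epsilon$ is a constant multiple of $s^{\rho-p^i}$. (If $i>0$, the first term vanishes.)

We now construct tangent vectors by Schiffer variation. Given $h\in k[[s]]$, reglue the formal disc at $Q$ to $C\setminus Q$ over $k[\epsilon]$, using the vector field $h/\omega_1$. This deformation is tangent to $S$, because its pairing with $\omega_1\omega_j$ is $\operatorname{Res}_Q(h\omega_j)=0$.

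The constant form $\omega_1$ on $(C\setminus Q)[\epsilon]$ becomes $\omega_1+\epsilon\,dh$ on the disc. It is therefore regular. It is killed by the Cartier operator, as one checks away from $Q$, so it generates the kernel. Its divisor near $Q$ is given by $s^\rho+\epsilon h'/u$. Comparing the two descriptions gives
$$h'/u\in k\cdot s^{\rho-p^i}\pmod{s^\rho}.$$

Taking $h=s$ gives $\rho=p^i$. For odd $p$, taking $h=s^2$ then gives $\rho=1$. For $p=2$, taking $h=s^3$ gives $\rho\le2$, and an exact form has only zeros of even order.

In the hyperelliptic case the deformation must be equivariant. If $Q\ne\iota Q$, we also perform the conjugate modification at $\iota Q$. If $Q=\iota Q$, we choose $s$ with $\iota^*s=-s$. The vector field $s/\omega_1$ is then invariant, so $\rho=p^i$ is odd. But regular forms have even order at Weierstrass points, a contradiction. This proves part 1.

Suppose that $\omega_2$ vanishes at every zero of $\omega_1$, and put $y=\omega_2/\omega_1$. For odd $p$, the function $y$ is regular, hence constant. For $p=2$, the form $y^2\omega_1$ is regular and killed by $\mathcal C$, so again $y$ is constant. This contradicts the independence of $\omega_1$ and $\omega_2$. ∎

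## 4. Attaching a supersingular tail

Let $C$ be a smooth curve of genus $g-1\ge1$, $p$-rank $f_0$ and $a$-number $1$. Put $n=g-1-f_0$. Let $X_0$ be obtained by attaching a supersingular elliptic curve $E$ at a point $P\in C$. In the hyperelliptic case $P$ is a Weierstrass point.

Let $R_E$ and $R_C$ be the deformation rings of $E$ and $C$. Then
$$R/(q)=(R_E\,\widehat\otimes\,R_C)[[x]],$$
where $x$ moves the attaching point to $P_x$. The variable $x$ is absent in the hyperelliptic case and when $g=2$; then $P_x$ means $P$. Modulo $q$, the modules $H$ and $\Omega$ are the direct sums of those of the two components.

Choose $e_0\in H$ lifting a generator of $H^1(\mathcal O)$ for the universal deformation of $E$. Choose $e_1\in H$ lifting a class for the universal deformation of $C$ whose reduction is a cyclic vector for the nilpotent part of $H^1(C,\mathcal O)$. Put $e_j=\varphi^{j-1}e_1$ for $1\le j\le n$. Then $e_0,\dots,e_n$ give a basis of $H'$, with dual basis $\omega_0,\dots,\omega_n$. In $H'$ we can write
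$$\varphi e_j=e_{j+1}\ \ (1\le j<n),\qquad \varphi e_n=\sum_{j=1}^na_je_j+be_0,\qquad \varphi e_0=\sum_{j=1}^nc_je_j+\tau e_0.\tag{4}$$

By Proposition 3.1, applied to $E$ and to $C$, the ring $R$ has coordinates $q,\tau,a_1,\dots,a_n,z,x$. Here $z$ denotes a list of lifts of the remaining coordinates of $R_C$. Put $J=(q,\tau,a_1,\dots,a_n,z)$.

**Lemma 4.1.** *The elements $b,c_1,\dots,c_n$ are divisible by $q$. Modulo $J$,*
$$b/q=(\text{unit})\cdot\omega_1(P_x),\qquad c_j/q=(\text{unit})\cdot\omega_j(P_x).$$

*Proof.* Divisibility follows from the direct sum decomposition modulo $q$.

Modulo $J$, the Jacobian is constant, and so are all the $e_j$ and $\omega_j$. By (3), $F(e_n)$ and $F(e_0)$ are congruent modulo $J$ to nonzero constant multiples of $\omega_1$ and $\omega_0$ respectively. We have $b=\langle F(e_n),\omega_0\rangle$ and $c_j=\langle F(e_0),\omega_j\rangle$.

By Lemma 2.3, modulo $J$ and up to nonzero constants, $b/q$ and $c_j/q$ are the coefficients of $dq$ in $[\omega_1,\omega_0]$ and $[\omega_0,\omega_j]$. Now apply Lemma 2.2, noting that $\omega_0$ vanishes nowhere on $E$. ∎

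**Proposition 4.2.** *For $f<g$, the general member of every component $S$ of $V_f(g)$ has $a$-number $1$.*

*Proof.* We use induction on $g$; the case $g=1$ is clear. The $a$-number is positive, so it suffices to bound it by $1$.

By Lemma 2.1 and (1), $S$ contains a curve $E\cup_PC$, where $E$ and $(C,P)$ are general members of components of $p$-rank loci in $\mathcal X_1$ and $\mathcal X'_{g-1}$. If $E$ or $C$ is ordinary, this curve has $a$-number at most $1$ by induction, and we conclude by semicontinuity.

Otherwise we are in the situation of Lemma 4.1. We have $\omega_1(P)\ne0$: this is clear if $C$ has genus one or $P$ is a general point, and it follows from Proposition 3.2 if $P$ is a Weierstrass point. So $b$ is $q$ times a unit. Wherever $q\ne0$, the vector $e_1$ is therefore cyclic in $H'$, and the $a$-number is at most $1$. This applies to the generic point of $S$. ∎

Proposition 3.2 now applies to every component of every $V_f(g)$ with $g\ge2$ and $f<g$.

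## 5. Local irreducibility

This section contains the main step. We keep the notation of (4).

**Proposition 5.1.** *The curve $X_0=E\cup_PC$ lies on exactly one component of $V_{f_0+r}(g)$ in each of the following cases.*

* **(I)** *$r=1$ and $\omega_1(P)\ne0$.*
* **(II)** *$r=0$, $\mathcal X_g=\overline{\mathcal M}_g$, $n\ge2$, $\omega_2(P)\ne0$, and $\omega_1$ vanishes at $P$ to order $m$, where $m=1$ for odd $p$ and $m=2$ for $p=2$.*

We need a criterion in terms of weighted initial forms. Give the variables of $R=k[[t_1,\dots,t_l]]$ positive rational weights. For an ideal $\mathfrak a$, let $\operatorname{in}(\mathfrak a)\subset k[t_1,\dots,t_l]$ be the ideal of lowest-weight parts of elements of $\mathfrak a$.

**Lemma 5.2.** *Let $I\subset R$ be an ideal, and let $I_0\subset\operatorname{in}(I)$ be a homogeneous ideal. Suppose that the scheme defined by $I_0$ has dimension at most $D$ and has at most one component of dimension $D$, along which it is generically reduced. Then $\operatorname{Spec}R/I$ has at most one component of dimension $D$.*

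*Proof.* Rescale the weights to be integers. Let $R_{>N}$ be the ideal of series whose terms all have weight greater than $N$. For $\mathfrak a\supset I$ put
$$\ell_{\mathfrak a}(N)=\dim_kR/(\mathfrak a+R_{>N})=\dim_k\big(k[t]/\operatorname{in}(\mathfrak a)\big)_{\le N}.$$
Comparison with the $\mathfrak m$-adic filtration shows that $\ell_{\mathfrak a}(N)$ has order of growth $N^{\dim R/\mathfrak a}$.

The limit $e(\mathfrak a)=\lim\ell_{\mathfrak a}(N)/N^D$ is additive over the $D$-dimensional components of $k[t]/\operatorname{in}(\mathfrak a)$, counted with multiplicity. By hypothesis, it therefore has a single value $e>0$ for all $\mathfrak a\supset I$ with $\dim R/\mathfrak a=D$. It is zero when the dimension is smaller.

Suppose that $\mathfrak p_1\ne\mathfrak p_2$ are primes of dimension $D$ containing $I$. Tensor the exact sequence
$$0\to R/(\mathfrak p_1\cap\mathfrak p_2)\to R/\mathfrak p_1\oplus R/\mathfrak p_2\to R/(\mathfrak p_1+\mathfrak p_2)\to0$$
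with $R/R_{>N}$. Right exactness gives
$$2e=e(\mathfrak p_1)+e(\mathfrak p_2)\le e(\mathfrak p_1\cap\mathfrak p_2)+e(\mathfrak p_1+\mathfrak p_2)=e,$$
a contradiction. ∎

*Proof of Proposition 5.1.*

**Step 1: equations.** For the moment regard $a_j,b,c_j,\tau$ as independent coordinates on $\mathbb A^{2n+2}$. Let $\mathcal N_r$ be the reduced closed subscheme where the operator (4) has stable rank at most $r$. The actual coefficients define a map $\psi:\operatorname{Spec}R\to\mathbb A^{2n+2}$. As a set, $\psi^{-1}(\mathcal N_r)$ is the preimage of $V_{f_0+r}$, so it has pure codimension $n+1-r$. We must show that it is irreducible.

Where $b\ne0$, the vector $e_1$ is cyclic and
$$e_0=b^{-1}\Big(\varphi^n-\sum_j a_j\varphi^{j-1}\Big)e_1.$$
Substitute this into the last relation of (4) and multiply by $b^p$. We obtain
$$\varphi^{n+1}e_1+\sum_{j=1}^{n+1}G_j\,\varphi^{j-1}e_1=0,$$
where, with $\delta=\tau b^{p-1}$ and $a_0=0$,
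$$G_j=\delta a_j-a_{j-1}^p-b^pc_j\quad(1\le j\le n),\qquad G_{n+1}=-\delta-a_n^p.$$
By (2), on $b\ne0$ the set $\mathcal N_r$ is given by $G_1=\dots=G_{n+1-r}=0$.

Where $b=0$, the span of $e_1,\dots,e_n$ is stable under $\varphi$, and $\varphi$ acts on the quotient with coefficient $\tau$. By (2), on $\mathcal N_r\cap\{b=0\}$ the point $(a_1,\dots,a_n,\tau)$ lies in a closed set of dimension $r$. This set is the origin if $r=0$, and the union of the $a_n$-axis and the $\tau$-axis if $r=1$.

**Step 2: weights.** For $\lambda\in k^\times$, rescale $e_0$ by $\lambda^{p^n+1}$, and rescale $e_j$ by $\lambda^{(p+1)p^{j-1}}$ for $j\ge1$. This preserves the shape of (4). Hence the ideal of $\mathcal N_r$ is homogeneous for the weights
$$\begin{aligned}
w(a_j)&=(p+1)(p^n-p^{j-1}), & w(b)&=p^{n+1}-1,\\
w(c_j)&=p^{n+1}+p-(p+1)p^{j-1}, & w(\tau)&=(p-1)(p^n+1).
\end{aligned}$$
Note that $w(b)=w(c_1)>w(c_2)>\cdots$, and that $w(c_1)-w(c_2)=p^2-1$.

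Give the coordinates $a_j,\tau$ of $R$ these same weights. We now choose weights for $q,x,z$ and define a homogeneous polynomial map $\psi_0$ to $\mathbb A^{2n+2}$. In both cases $\psi_0$ preserves the coordinates $a_j$ and $\tau$.

*Case (I).* Put $w(q)=w(b)$, and give $x$ and $z$ weight $1$. Define $\psi_0$ by
$$b=\beta q,\qquad c_1=\gamma_1q,\qquad c_j=0\quad(j\ge2).$$

*Case (II).* Put $w(q)=w(c_2)=p^{n+1}-p^2$, $w(x)=(p^2-1)/m$ and $w(z)=p^2$. Define $\psi_0$ by
$$b=\beta qx^m,\qquad c_1=\gamma_1qx^m,\qquad c_2=\gamma_2q,\qquad c_j=0\quad(j\ge3).$$

By Lemma 4.1, there are constants $\beta,\gamma_i\in k^\times$ with the following property: for every coordinate $y$ of $\mathbb A^{2n+2}$,
$$\psi^*y=\psi_0^*y+(\text{terms of weight greater than }w(y)).$$
For the coordinates $c_j$ that were set to zero, this holds because $q$ divides $\psi^*c_j$ and $w(q)>w(c_j)$. For $b$ and $c_1$ in case (II), it holds because $n\ge2$, so that every generator $q,\tau,a_j,z$ of $J$ has weight greater than $p^2-1=w(x^m)$. In the remaining cases $\psi^*y$ is a coordinate, or $q$ times a unit.

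Thus for homogeneous $G$, the polynomial $\psi_0^*G$ is either zero or the initial form of $\psi^*G$. So the ideal of the scheme $Y=\psi_0^{-1}(\mathcal N_r)$ is contained in the initial ideal of $\psi^{-1}(\mathcal N_r)$.

**Step 3: the scheme $Y$.** The polynomial $\psi_0^*b$ involves only $q$ and $x$. By Step 1, $Y\cap\{b=0\}$ therefore has codimension at least $n+2-r$.

Let $Y^\circ$ be the scheme defined by $G_1=\dots=G_{n+1-r}=0$ and $b\ne0$, after the substitution $\psi_0$. Then $Y\cap\{b\ne0\}$ is a closed subscheme of $Y^\circ$ with the same points. By Lemma 5.2, it suffices to show that $Y^\circ$ is smooth of codimension $n+1-r$ and has at most one component. In both cases $\delta$ is invertible on $Y^\circ$, because $\delta a_1=b^pc_1$.

In case (I), the equations $G_1,\dots,G_n$ successively express $a_1,\dots,a_n$ as regular functions on the open set $q\tau\ne0$ in the space of the other coordinates. So $Y^\circ$ is isomorphic to that open set.

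In case (II), the Jacobian determinant of $G_1,\dots,G_{n+1}$ with respect to $a_1,\dots,a_n,\tau$ is $-\delta^nb^{p-1}$. Hence $Y^\circ$ is étale over the affine space with coordinates $(q,x,z)$.

Moreover, a point of $Y^\circ$ is determined by the values of $a_n$, $b$ and $z$:

* $G_{n+1}$ determines $\delta$, and hence $\tau$;
* $G_n,\dots,G_3$ determine $a_{n-1},\dots,a_2$, since $p$-th roots are unique;
* $G_1$ determines $a_1$, since $c_1=\gamma_1b/\beta$;
* $G_2$ determines $c_2$, and hence $q$;
* $b=\beta qx^m$ determines $x$, since $m$ is a power of $p$.

So $Y^\circ$ maps injectively to an affine space of the same dimension. The image of each component contains a dense open set. Distinct components are disjoint, because $Y^\circ$ is smooth. Hence there is at most one. ∎

## 6. Proof of Theorem A

We show that $V_f(g)$ is irreducible, by induction on $g$. The case $f=g$ is trivial.

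### Positive $p$-rank

Let $1\le f\le g-1$, and let $\kappa$ be the clutching map of a tail divisor. By induction $V'_f(g-1)$ is irreducible. So the components of $\kappa^{-1}(V_f)$ are
$$\Gamma_E=\{E\}\times V'_f(g-1)\qquad\text{and}\qquad\Gamma_Z=\mathcal X_1\times Z.$$
Here $E$ runs over the supersingular points of $\mathcal X_1$, and $Z$ runs over the components of $V'_{f-1}(g-1)$. Both families are nonempty.

Fix $E$ and $Z$, and let $(C,P)$ be a general point of $Z$. By Propositions 4.2 and 3.2, the curve $E\cup_PC$ satisfies hypothesis (I), with $f_0=f-1$. It lies in both $\kappa(\Gamma_E)$ and $\kappa(\Gamma_Z)$. By Proposition 5.1, any component of $V_f$ containing $\kappa(\Gamma_E)$ equals any component containing $\kappa(\Gamma_Z)$.

This holds for all $E$ and $Z$. By (1), exactly one component of $V_f$ meets the given tail divisor. For $\overline{\mathcal M}_g$ there is only one tail divisor, and Lemma 2.1 finishes the proof.

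In the hyperelliptic case, let $S_I$ be the component meeting $D_I$. We must show that $S_I=S_{I'}$ for all triples $I,I'$. It suffices to do so when $K=I\cup I'$ has four elements.

Choose a point of $D_K$ whose $K$-side gives a supersingular elliptic curve and whose other side has $p$-rank zero. The resulting curve has $p$-rank $1\le f$. Moving $*$ on the $K$-side traces out a complete irreducible curve in $V_f$. This curve meets $D_I$ when $*$ collides with the label in $K\setminus I$, and similarly it meets $D_{I'}$. A component of $V_f$ containing it equals both $S_I$ and $S_{I'}$.

### $p$-rank zero

Now let $\mathcal X_g=\overline{\mathcal M}_g$. The case $g=3$ is known [AP1, §3.2]. Indeed, $\mathcal M_3^0$ has pure dimension $3$ and injects into the $p$-rank zero locus of $\mathcal A_3$, which is irreducible of dimension $3$ [CO].

Let $g\ge4$. By induction, $\kappa^{-1}(V_0)$ is the disjoint union of the irreducible sets $\Gamma_E=\{E\}\times V'_0(g-1)$, with $E$ supersingular.

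Take a general $C\in V_0(g-1)$ and a point $P$ as in Proposition 3.2(2). Then $E\cup_PC$ satisfies hypothesis (II). So $\kappa(\Gamma_E)$ lies in a unique component $S_E$ of $V_0$. By Lemma 2.1 and (1), every component is of this form.

Let $E'$ be another supersingular elliptic curve. Attach both $E$ and $E'$ to a curve of genus $g-2$ and $p$-rank zero. The result lies in $\kappa(\Gamma_E)\cap\kappa(\Gamma_{E'})$. So $\kappa^{-1}(S_E)$ meets $\Gamma_{E'}$. By (1) and disjointness, it contains $\Gamma_{E'}$. Hence $S_E=S_{E'}$. ∎

## 7. Proof of Theorem B

The $a$-number is given by Proposition 4.2. For the Newton polygon, put $n=g-f$. Every symmetric polygon of dimension $g$ and $p$-rank $f$ lies on or above $\mathrm{ord}^f\oplus\nu_n$. For $n\le2$ there is only one such polygon, so assume $n\ge3$.

### The case $f=0$

Let $C$ be a general point of the component, and use the notation of §3. The ring $A=R/(a_1,\dots,a_g)$ is a power series ring $k[[t_1,\dots,t_l]]$. Lift it to $W(k)[[t_1,\dots,t_l]]$, with Frobenius $t_i\mapsto t_i^p$. Let $(M,\nabla,F)$ be the first crystalline cohomology of the Jacobian, evaluated on this lift. Then $M/pM=H_{\rm dR}$. The differential of the Frobenius lift is divisible by $p$, so $\nabla(F^jv)\equiv0\pmod{p^j}$ for all $v\in M$.

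Lift $e_1\in H$ to $e\in M$. Since $\varphi^g=0$ over $A$, the class of $F^ge$ modulo $p$ lies in $\Omega$. Therefore
$$F^{g+1}e=py$$
for some $y\in M$, and $y$ is horizontal modulo $p$. Put $\theta=\langle y\bmod p,\ \omega_2\rangle\in A$.

**Claim 1.** *At a geometric point of $\operatorname{Spec}A$ where $\theta\ne0$, the Newton polygon is $\nu_g$.*

Let $K$ be the field of the point and $\mathbb D$ the Dieudonné module there, so that $\mathbb D/V\mathbb D=H\otimes K$. For $v\in\mathbb D$, the class of $F^gv$ modulo $p$ is a regular form killed by $V$, hence a multiple of $\omega_1$. Thus $F^{g+1}v=pv'$, where $Vv'=F^gv$. Modulo $p$ we have $V\omega_2=\omega_1$ and $\ker V=\operatorname{im}F$. It follows that
$$v'\bmod p\ \in\ K\omega_2+F(\mathbb D/p\mathbb D).\tag{5}$$

Put $L=F\mathbb D+V\mathbb D$, $L'=F^2\mathbb D+V\mathbb D$ and $\Phi=F^g/p$. By (5), and since $g\ge3$,
$$\Phi(F\mathbb D)\subset L,\qquad\Phi(F^2\mathbb D)\subset FL\subset L',\qquad\Phi(V\mathbb D)=F^{g-1}\mathbb D\subset L'.$$
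So $\Phi$ preserves $L$ and $L'$. The quotient $L/L'$ is a line spanned by $Fe$, and $\Phi(Fe)=y\equiv\theta\,Fe\pmod{L'}$.

If $\theta\ne0$, then $\Phi$ is not topologically nilpotent on $L$, so it has a slope $0$. Thus $F$ has a slope $1/g$. By symmetry the polygon is $\nu_g$.

**Claim 2.** *The element $\theta$ is nonzero in $A$.*

Formula (5) holds at every geometric point. At the closed point it gives $y\equiv c\,\omega_2+F(h)$, with $h=\sum\lambda_je_j$ and $c,\lambda_j\in k$. We have $c\ne0$, because $Vy=F^ge$ is nonzero modulo $p$ by (3).

Use the same formula to define $h$ over $A$. Then $s=y-F(h)\in H_{\rm dR}$ is horizontal, it reduces to $c\,\omega_2$ at the closed point, and $\langle s,\omega_2\rangle=\theta-\lambda_1^p$. By Lemma 2.3, $d\theta$ is a nonzero multiple of the class of $\omega_2^2$ in the cotangent space of $A$.

By Proposition 3.1, this class vanishes only if $\omega_2^2\in\omega_1\cdot H^0(C,\omega_C)$. That is impossible by Proposition 3.2(2). So $\theta\ne0$, and the generic polygon is $\nu_g$.

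### The case $f\ge1$

Attach an ordinary curve of genus $f$ to a curve of genus $n$ with polygon $\nu_n$. In the hyperelliptic case, join them at Weierstrass points. This gives a point of $V_f(g)$ of compact type with polygon $\mathrm{ord}^f\oplus\nu_n$.

By Theorem A, $V_f(g)$ is irreducible. By Grothendieck's specialization theorem its generic polygon lies on or below this one, and so equals it. ∎

## 8. Proof of Theorem C

Let $X_0$ be a stable curve whose components are $n$ supersingular elliptic curves $E_1,\dots,E_n$, and which has $g-1$ nodes. We require that each node joins two distinct components, and that **any two components meet in at least two nodes**. This is possible because $g-1\ge n(n-1)$. The genus of $X_0$ is $n+(g-1)-n+1=g$.

Let $R$ be the deformation ring of $X_0$, and let $q_\alpha$ be the parameter of the node $\alpha$. We apply the degeneration theory of [FC, Chs. II–III] to the semiabelian scheme $\mathcal J=\operatorname{Pic}^0(X/R)$. Its Raynaud extension
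$$0\to T\to\widetilde{\mathcal J}\to B\to0$$
has the following properties.

* $T$ is a torus of rank $g-n$, and $B$ is a principally polarized abelian scheme over $R$ with special fibre $B_0=\prod E_i$.
* Where $X$ is smooth, $\mathcal J[p^\infty]$ is an extension of an étale $p$-divisible group by $\widetilde{\mathcal J}[p^\infty]$ [FC, III.7]. At a geometric point of this locus the multiplicative and étale parts split off, so
$$\mathcal J[p^\infty]\cong B[p^\infty]\oplus(\mu_{p^\infty}\oplus\mathbb Q_p/\mathbb Z_p)^{g-n}.\tag{6}$$
* The invariant differentials of $B$ form a direct summand $\Omega_B\subset\Omega$. The Kodaira–Spencer pairing of $B$ is the restriction of $[\ ,\ ]$ to $\Omega_B$ [FC, III.9].

Choose a basis $\omega_1,\dots,\omega_n$ of $\Omega_B$ such that $\omega_i$ reduces to a nonzero regular form on $E_i$, extended by zero to $X_0$. Let $R_B$ be the deformation ring of the principally polarized abelian variety $B_0$. Its cotangent space has a basis consisting of the symmetric products $\omega_i\cdot\omega_j$ with $i\le j$. The classifying map $R_B\to R$ sends $\omega_i\cdot\omega_j$ to $[\omega_i,\omega_j]\in\mathfrak m/\mathfrak m^2$.

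We compute these cotangent vectors. The map from $\mathfrak m/\mathfrak m^2$ to the logarithmic cotangent space $H^0(X_0,\omega_{X_0}^{\otimes2})$ has kernel spanned by the $dq_\alpha$. It sends $[\omega_i,\omega_j]$ to $\pm\omega_i\omega_j$. The squares $\omega_i^2$ are linearly independent on $X_0$. Hence the vectors $[\omega_i,\omega_i]$ are independent modulo the $dq_\alpha$.

For $i\ne j$ the product $\omega_i\omega_j$ vanishes on $X_0$, so $[\omega_i,\omega_j]$ is a combination of the $dq_\alpha$. To find the coefficient of $dq_\alpha$, divide $X_0$ into subcurves $Y\supset E_i$ and $Y'\supset E_j$ joined by $\alpha$, and apply Lemma 2.2 with $A=k[[q_\alpha]]$. This gives
$$[\omega_i,\omega_j]=\sum_{\alpha\in E_i\cap E_j}u_\alpha\,dq_\alpha,\qquad u_\alpha\in k^\times.$$

These sums involve disjoint sets of nodes, and each has at least two terms. So for any single node $\alpha$, the vectors $[\omega_i,\omega_j]$ with $i\le j$, together with $dq_\alpha$, are linearly independent. Therefore **$R$ is a power series ring over $R_B$, and any one $q_\alpha$ can be taken as one of the variables.**

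The closure of every Newton stratum and of every Ekedahl–Oort stratum of $\mathcal A_n$ contains the superspecial points [O2, O3]. So we may choose a generic point $\mathfrak p\in\operatorname{Spec}R_B$ of the stratum of $\xi$. By the previous paragraph, $\mathfrak pR$ is a prime of the same height, it lies over $\mathfrak p$, and it contains no $q_\alpha$.

The curve at $\mathfrak pR$ is therefore smooth. By (6) it has type $\xi\oplus\mathrm{ord}^{g-n}$, and $\mathfrak pR$ is a generic point of the locus of smooth curves of this type in $\operatorname{Spec}R$. Since $\operatorname{Spec}R\to\overline{\mathcal M}_g$ is flat, the corresponding locally closed locus in $\mathcal M_g$ has a component of the stated codimension. In particular it has a $k$-point. ∎
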